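\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\fL}{{\mathfrak L}}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Standard descriptions of abstract representations]{On standard descriptions of abstract representations of $\mathbf{SL}_{n,D}$ and related groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of I.~Rapinchuk's theorem that the Borel--Tits conjecture holds for $\mathbf{SL}_{n,D}$, where $D$ is a finite-dimensional central division algebra in characteristic zero. Algebraic rings, Steinberg groups and $K_2$ are replaced by one dimension count, based on the fact that a power of the generic point is a product of elementary matrices. The proof includes the case $n=2$ and, with a theorem of Gille, extends to all isotropic simply connected absolutely almost simple groups in characteristic zero. We also give a direct proof of Rapinchuk's linear bound for the dimensions of character varieties of elementary Chevalley groups.
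\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The main purpose of this paper is to simplify the proof of the theorem of I.~Rapinchuk (\cite{R2}, Theorem 1) on abstract representations of special linear groups over division algebras. We also reprove the second result of \cite{R2}, on character varieties. The two proofs are independent of each other.

We first recall the problem. For an algebraic group $G$ over a field $k$, let $G^+\subset G(k)$ be the normal subgroup generated by the groups $R_u(P)(k)$, where $P$ runs through the parabolic $k$-subgroups. Let $C$ be a finite-dimensional commutative algebra over a field $K$ and $f\colon k\to C$ a ring homomorphism. Then $G(C)$ is an algebraic $K$-group by restriction of scalars, and $f$ induces a homomorphism $F\colon G(k)\to G(C)$. We say that an abstract representation $\rho$ of $G^+$ or $G(k)$ in $GL_m(K)$ has a \emph{standard description} if
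\begin{equation}\tag{BT}
\rho(g)=\sigma(F(g))\quad\text{for all } g\in G^+,
\end{equation}
for some such $C$ and $f$ and some morphism of algebraic $K$-groups $\sigma\colon G(C)\to\overline{\rho(G^+)}$. The conjecture of Borel and Tits (\cite{BT}, 8.19; we follow the formulation in \cite{R3}, \S 1) predicts the existence of such descriptions.

Given a finite-dimensional central division $k$-algebra $D$, write $\mathbf{SL}_{n,D}$ for the $k$-group of elements of reduced norm one in $M_n(D)$.

\begin{mainthm}\label{T1}
Let $k$ and $K$ be fields of characteristic $0$, with $K$ algebraically closed, and let $G=\mathbf{SL}_{n,D}$ with $n\geq 2$.

{\rm (a)} Every abstract representation $\rho\colon G^+\to GL_m(K)$ has a standard description in which $f(k)$ is Zariski-dense in $C$ and $\sigma(G(C))=\overline{\rho(G^+)}$.

{\rm (b)} If $\rho$ is defined on all of $G(k)$, then
$$
\rho(g)=\sigma(F(g))\,\chi(g)\quad\text{for all } g\in G(k),
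$$
where $\chi$ is a representation of $G(k)/G^+=SK_1(D)$ whose image is finite and centralizes $\sigma(G(C))$. A factorization {\rm (BT)} valid on all of $G(k)$ exists if and only if $\chi=1$.
\end{mainthm}

For $n\geq3$, part (a) is what is proved in \cite{R2} (Theorems 1 and 3.1). Theorem 1 of that paper is phrased for $G(k)$, but its proof treats $G^+$. The two groups agree when $SK_1(D)=1$. Otherwise the factor $\chi$ cannot be omitted (Remark \ref{R:SK}), and (b) is the exact statement for $G(k)$.

Borel and Tits \cite{BT} treated homomorphisms with reductive image. For split groups, commutative unipotent radicals were handled by Lifschitz and A.~Rapinchuk \cite{LR}, and the general case in rank $\geq 2$ by I.~Rapinchuk \cite{R1}. The method of \cite{R1} and \cite{R2} attaches an algebraic ring to $\rho$, following Kassabov and Sapir \cite{KS}, and determines its structure. It then lifts $\rho$ to a Steinberg group, descends by means of a description of $K_2$, and proves that the resulting map is regular. We know of no other proof for $\mathbf{SL}_{n,D}$. The same method was later applied to some quasi-split unitary groups, for images with commutative unipotent radical \cite{RR}.

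Our proof has two steps. Logarithms of root elements produce $C$ by linear algebra. We then consider the Zariski closure $\G$ of the group of all pairs $(F(g),\rho(g))$, $g\in G^+$. If $s$ is the degree of $D$, the $s$th power of a generic element of $G$ is a product of elementary matrices with rational functions as entries. Consequently the $s$th power map of $\G$ factors rationally through $G(C)$. This gives $\dim\G\leq\dim G(C)$, and simple connectedness forces $\G$ to be the graph of a morphism.

Several ingredients are familiar. The use of a split torus to prove unipotence is in \cite{BT}. The analysis of representations through relations among elementary matrices is due to Steinberg \cite{Stb2}, and the recovery of a ring from a root subgroup comes from \cite{KS} and \cite{R1}. Closures of graphs are a standard device in rigidity theory. The step we have not found in the literature is the dimension count using the power map. It is not special to type $A$: Theorem \ref{T:iso} extends part (a) to all isotropic simply connected absolutely almost simple groups.

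For the second result, let $\Phi$ be a reduced irreducible root system of rank $\geq2$ and $R$ a finitely generated commutative ring. As in \cite{R1}, call $(\Phi,R)$ \emph{nice} if $2$ is invertible in $R$ when $\Phi\supset B_2$, and $6$ is invertible when $\Phi=G_2$. The elementary subgroup $\Gamma=E(\Phi,R)$ of the universal Chevalley group is finitely generated (cf.~\cite{EJK}). So the variety $X_m(\Gamma)$ of its $m$-dimensional characters, over an algebraically closed field of characteristic $0$, is defined.

\begin{mainthm}\label{T2}
Suppose that $(\Phi,R)$ is nice, and let $\delta$ be the Krull dimension of $R\otimes\Q$, with $\delta=0$ if this ring is zero. Then $\dim X_m(\Gamma)\leq\delta m$ for all $m\geq1$.
\end{mainthm}

In \cite{R2}, this is proved with the number of generators of $R$ in place of $\delta$, using property (T), the main theorem of \cite{R1}, and an estimate for $H^1$. We bound the transcendence degree of the field of traces directly.

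The paper is arranged as follows. In \S\ref{S:P} we prove two classical facts, and in \S\ref{S:M} we deduce Theorem \ref{T1}. Isotropic groups are treated in \S\ref{S:I}, and Theorem \ref{T2} in \S\ref{S:X}.

\medskip

\noindent{\bf Notations and conventions.} Rings are associative and unital, and fields have characteristic $0$. The zero algebra is allowed as $C$; it gives the trivial representation. Algebraic groups are affine, and those over $K$ are identified with their $K$-points. Topological terms refer to the Zariski topology, and $H^\circ$ is the identity component of $H$. For a ring $B$ and a pair $q=(i,j)$ of distinct indices, $e_q(b)$ is the elementary matrix with entry $b\in B$ in position $q$. These matrices generate $E_n(B)$.

\section{$K$-theoretic and geometric preliminaries}\label{S:P}

Let $G=\mathbf{SL}_{n,D}$, where $n\geq2$ and $\dim_kD=s^2$. For a division ring $\Delta$ and $N\geq 2$, the Dieudonn\'e determinant
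$$
\det\colon GL_N(\Delta)\to\Delta^\times/[\Delta^\times,\Delta^\times]
$$
is a homomorphism with kernel $E_N(\Delta)$, and is multiplicative over diagonal blocks (\cite{Dr}, \S20). In particular, $E_n(D)$ is normal in $G(k)$ with abelian quotient. Since the minimal parabolic $k$-subgroups are conjugate to the upper triangular one, $G^+=E_n(D)$. Note also that
$$
E_n(M_t(B))=E_{nt}(B)
$$
for every ring $B$: an elementary matrix inside a diagonal block is a commutator of two elementary matrices outside the diagonal blocks.

The first lemma is the classical bound for the exponent of $SK_1$ (cf.~\cite{Dr}, \S23).

\begin{lemma}\label{L:SK}
If $k'/k$ is a field extension and $g\in G(k')$, then $g^s\in E_n(D\otimes_kk')$.
\end{lemma}

\begin{proof}
Put $A=D\otimes_kk'$ and $L'=L\otimes_kk'$, where $L$ is a maximal subfield of $D$. Then $L'$ is a product of fields, $\dim_{k'}L'=s$, and $A\otimes_{k'}L'\simeq M_s(L')$. Hence
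$$
g\in SL_{ns}(L')=E_{ns}(L')=E_n(A\otimes_{k'}L').
$$
The regular representation of $L'$ gives a ring homomorphism $A\otimes_{k'}L'\to M_s(A)$ with $a\otimes1\mapsto aI_s$. The image of $g$ therefore lies in $E_{ns}(A)$, and it is conjugate by a permutation matrix to $\mathrm{diag}(g,\dots,g)$, with $s$ blocks. Write $A=M_t(\Delta)$ with $\Delta$ a division ring. Taking determinants over $\Delta$ gives $\det(g)^s=1$, so $g^s\in E_{nt}(\Delta)=E_n(A)$.
\end{proof}

\begin{cor}\label{C:word}
There exist a nonempty principal open $k$-subset $\Omega=\{\varphi\neq0\}$ of $G$, pairs $q_1,\dots,q_v$, and elements $a_1,\dots,a_v\in D\otimes_kk[\Omega]$ such that
\begin{equation}\label{E:word}
x^s=e_{q_1}(a_1(x))\cdots e_{q_v}(a_v(x))
\end{equation}
for every commutative $k$-algebra $A$ and every $x\in\Omega(A)$.
\end{cor}

\begin{proof}
Apply the lemma to the generic point $\xi\in G(k[G])\subset G(k(G))$, and write $\xi^s=\prod e_{q_l}(a_l)$ with $a_l\in D\otimes_kk(G)$. Let $\varphi\in k[G]$ be a common denominator of the $a_l$. The equality then holds over the subring $k[\Omega]=k[G][\varphi^{-1}]$ of $k(G)$. Its image under $x\colon k[\Omega]\to A$ is (\ref{E:word}).
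\end{proof}

Next we recall some facts about algebraic groups in characteristic $0$. Unipotent groups are connected and torsion-free, and bijective morphisms of algebraic groups are isomorphisms. Moreover,
\begin{equation}\tag{P}
\text{on a connected algebraic group, the map } z\mapsto z^s \text{ is dominant,}
\end{equation}
because its differential at the identity is multiplication by $s$.

\begin{lemma}\label{L:sc}
Let $G$ be any simply connected semisimple $k$-group, $C$ a finite-dimensional commutative algebra over an algebraically closed field $K$, and $f\colon k\to C$ a ring homomorphism. Then $G(C)$ is connected. If $\G$ is a connected $K$-group, every surjective morphism $p\colon\G\to G(C)$ with finite kernel is an isomorphism.
\end{lemma}

\begin{proof}
Let $J$ be the nilradical of $C$. As $C/J\simeq K^r$, the group $S=G(C/J)$ is a product of groups obtained from $G$ by embeddings $k\to K$, so it is semisimple and simply connected. The reduction $G(C)\to S$ is surjective because $G$ is smooth. Its kernel $U$ consists of matrices congruent to $1$ modulo $J$, hence is unipotent. Thus $G(C)$ is connected.

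Put $N=p^{-1}(U)$. The isogeny $\G/N^\circ\to S$ is an isomorphism, so $N$ is connected. A torus in $N$ maps trivially to $U$, and is therefore trivial. So $N$ is unipotent, and its finite subgroup $\ker p$ is trivial.
\end{proof}

\section{Abstract homomorphisms over division algebras}\label{S:M}

In this section we prove Theorem \ref{T1}. Fix a representation $\rho\colon G^+=E_n(D)\to GL_m(K)$. We begin by constructing $C$.

\begin{prop}\label{P:C}
There exist a finite-dimensional commutative $K$-algebra $C$, a ring homomorphism $f\colon k\to C$ whose image spans $C$ over $K$, and $K$-linear maps $X_q\colon D\otimes_kC\to M_m(K)$ with nilpotent values, such that
$$
\rho(e_q(a))=\exp X_q(a\otimes1)\quad\text{for all pairs } q \text{ and all } a\in D.
$$
\end{prop}

\begin{proof}
For $q=(i,j)$ and $c\in k^\times$, let $h\in SL_n(k)\subset G^+$ be the diagonal matrix with $c$ in place $i$, $c^{-1}$ in place $j$, and $1$ elsewhere. Then
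\begin{equation}\label{E:scale}
h\,e_q(a)\,h^{-1}=e_q(c^2a)\quad\text{for all } a\in D.
\end{equation}
Taking $c=2$, we see that $\rho(e_q(a))$ is conjugate to its fourth power. So $\lambda\mapsto\lambda^4$ permutes its eigenvalues, and they all satisfy $\lambda^M=1$ with $M=4^{m!}-1$. Since $M$ does not depend on $a$, the matrix $\rho(e_q(a))=\rho(e_q(a/M))^M$ is unipotent.

The map $a\mapsto\log\rho(e_q(a))$ is additive, hence $\Q$-linear, and its values are commuting nilpotent matrices. Put $\Lambda=k\otimes_\Q K$ and extend this map $K$-linearly to
$$
X_q\colon D\otimes_\Q K=D\otimes_k\Lambda\longrightarrow M_m(K).
$$
The values of $X_q$ are still nilpotent. By (\ref{E:scale}), we have $X_q(c^2b)=\rho(h)X_q(b)\rho(h)^{-1}$ for all $b$. Thus $\ker X_q$ is stable under multiplication by the squares of $k$. Since $4c=(c+1)^2-(c-1)^2$, it is a $\Lambda$-submodule.

The $\Lambda$-module $W=\bigoplus_q(D\otimes_k\Lambda)/\ker X_q$ is finite-dimensional over $K$. Let $C$ be the image of $\Lambda$ in $\mathrm{End}_K(W)$, and $f\colon k\to C$ the natural map. Every $X_q$ then factors through $D\otimes_kC$.
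\end{proof}

If $C=0$, then $\rho$ is trivial and (a) is clear, so assume $C\neq0$. The $\Q$-span of a basis of a finite-dimensional $K$-vector space is dense. Hence $f(k)$ is dense in $C$, and $D\otimes1$ is dense in $B=D\otimes_kC$. Set
$$
\Theta=\{(F(g),\rho(g))\mid g\in G^+\},\qquad \G=\overline{\Theta}\subset G(C)\times GL_m(K).
$$

\begin{prop}\label{P:graph}
The first projection $p\colon\G\to G(C)$ is an isomorphism of algebraic groups.
\end{prop}

\begin{proof}
Consider the polynomial maps
$$
y_q\colon B\to G(C)\times GL_m(K),\qquad y_q(b)=(e_q(b),\exp X_q(b)).
$$
The elements $y_q(a\otimes1)=(F(e_q(a)),\rho(e_q(a)))$, $a\in D$, generate $\Theta$. By density, $y_q(B)\subset\G$. Since $y_q(B)$ is irreducible and contains $1$, it lies in $\G^\circ$. Hence $\Theta\subset\G^\circ$, and $\G$ is connected.

Take $\Omega$ as in Corollary \ref{C:word}. The set $\Omega(C)=\{x\in G(C)\mid\varphi(x)\in C^\times\}$ is open. For $g\in G(k)$ we have $\varphi(F(g))=f(\varphi(g))$, so $F(g)\in\Omega(C)$ if and only if $g\in\Omega(k)$. In particular $\Omega(C)\neq\varnothing$, since $G(k)$ is dense in $G$ (\cite{Bo}, 18.3). As inversion is regular on $C^\times$, the formula
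$$
\tau(x)=y_{q_1}(a_1(x))\cdots y_{q_v}(a_v(x))
$$
defines a regular map of $K$-varieties $\tau\colon\Omega(C)\to\G$. By (\ref{E:word}), $p(\tau(x))=x^s$. Applying (P) to $G(C)$, we see that the closed subgroup $p(\G)$ is dense. So $p$ is surjective.

We claim that
\begin{equation}\label{E:key}
z^s=\tau(p(z))\quad\text{for all } z\in p^{-1}(\Omega(C)).
\end{equation}
Both sides are regular on this nonempty open subset of $\G$, so it suffices to consider those of its points $z=(F(g),\rho(g))$ that lie in $\Theta$. For these, $g\in\Omega(k)$ and $a_l(F(g))=a_l(g)\otimes1$. Applying the homomorphism $(F,\rho)$ to the equality $g^s=\prod e_{q_l}(a_l(g))$ gives (\ref{E:key}).

Now (\ref{E:key}) and (P), applied to $\G$, show that $\tau$ is dominant. Therefore $\dim\G\leq\dim G(C)$, and $\ker p$ is finite. Lemma \ref{L:sc} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
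(a) Let $\sigma$ be the composition of $p^{-1}$ with the second projection. Then $\sigma(F(g))=\rho(g)$ for $g\in G^+$. The image of $\sigma$ is closed and contains $\rho(G^+)$ as a dense subset.

(b) Put $\chi(g)=\sigma(F(g))^{-1}\rho(g)$. The homomorphisms $\rho$ and $\sigma\circ F$ agree on the normal subgroup $G^+$. So $\chi(g)$ centralizes $\rho(G^+)$, and hence its closure $\sigma(G(C))$. It follows that $\chi$ is a homomorphism, trivial on $G^+$. Its image is abelian and, by Lemma \ref{L:SK}, killed by $s$. It is therefore diagonalizable and finite.

If $\chi=1$, then (BT) holds on $G(k)$. Conversely, suppose that $\rho=\sigma'\circ F'$ on $G(k)$ for some $C',f',\sigma'$. Let $C''$ be the $K$-span of $(f,f')(k)$ in $C\times C'$. Proposition \ref{P:graph}, applied to $C''$ and the trivial representation with all $X_q=0$, shows that the image of $G^+$ is dense in $G(C'')$. Thus $\sigma$ and $\sigma'$ induce the same morphism on $G(C'')$, and $\chi=1$.
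\end{proof}

\begin{remark}\label{R:SK}
There are division algebras in characteristic $0$ with $SK_1(D)\neq1$ \cite{Pl}. A nontrivial character of $SK_1(D)$ gives a homomorphism of $G(k)$ onto a nontrivial finite group $H\subset K^\times$. It cannot factor through a morphism $G(C)\to H$, since $G(C)$ is connected. So the factor $\chi$ is needed whenever $G(k)\neq G^+$.
\end{remark}

\section{Applications to other isotropic groups}\label{S:I}

To pass to arbitrary isotropic groups, we need a substitute for Lemma \ref{L:SK}. Recall that $g\in G(k')$ is \emph{$R$-trivial} if there is a rational map $\mathbb A^1\dashrightarrow G$ over $k'$ that is defined at $0$ and $1$ and takes the values $1$ and $g$ there. We use two results, valid for an isotropic simply connected absolutely almost simple group $G$ over a field $k'$:
\begin{itemize}
\item $G(k')^+$ is generated by the $k'$-points of the unipotent radicals of any two opposite proper parabolic $k'$-subgroups (\cite{BT}, Proposition 6.2);
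\item every $R$-trivial element of $G(k')$ lies in $G(k')^+$ (\cite{Gi}, Th\'eor\`eme 7.2).
\end{itemize}

\begin{thm}\label{T:iso}
Theorem {\rm\ref{T1}(a)} holds for every isotropic simply connected absolutely almost simple group $G$ over a field $k$ of characteristic $0$.
\end{thm}

\begin{proof}
The proofs of Corollary \ref{C:word} and Propositions \ref{P:C} and \ref{P:graph} apply, with $V_q$ in place of $D$, to any finite family of $k$-homomorphisms $e_q\colon V_q\to G$ of vector groups such that

(i) the groups $e_q(V_q(k))$ generate $G^+$;

(ii) for each $q$ and $c\in k^\times$, some $h\in G^+$ satisfies (\ref{E:scale}) for all $a\in V_q(k)$;

(iii) for some $s\geq1$, the power $\xi^s$ of the generic point lies in the group generated by the $e_q(V_q(k'))$, where $k'=k(G)$.

Let $U$ and $U^-$ be the unipotent radicals of opposite proper parabolic $k$-subgroups. Choose bases of their Lie algebras adapted to the descending central series. For each basis vector $z_q$, put $V_q=\mathbb G_a$ and $e_q(t)=\exp(tz_q)$. Over any extension of $k$, these one-parameter groups generate the groups of points of $U$ and $U^-$. This gives (i), and reduces (iii) to showing that $\xi^s\in G(k')^+$ for some $s$.

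By the Jacobson--Morozov theorem, $e_q$ extends from the upper unitriangular group to a $k$-homomorphism $SL_2\to G$. The images of the two unitriangular groups lie in the unipotent radicals of the parabolic subgroups defined by the diagonal cocharacter and its inverse. So $SL_2(k)$ maps into $G^+$, and the image of $\mathrm{diag}(c,c^{-1})$ satisfies (ii).

Finally, $\xi$ is regular semisimple, so it lies in a maximal $k'$-torus $T$. Let $\ell/k'$ be a finite extension splitting $T$, and put $s=[\ell:k']$. The norm $R_{\ell/k'}(T_\ell)\to T$ sends $\xi$ to $\xi^s$. Its source is an open subset of an affine space over $k'$. Restricting the norm to a line through $1$ and $\xi$ shows that $\xi^s$ is $R$-trivial. This proves (iii).
\end{proof}

\begin{remark}
In Theorems \ref{T1}(a) and \ref{T:iso}, the field $K$ need not be algebraically closed. Proposition \ref{P:C} does not use this assumption. The group $\G$ is defined over $K$, being the closure of a group of $K$-points, and one can check that $p$ is an isomorphism over $\overline K$.
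\end{remark}

\section{Dimensions of character varieties}\label{S:X}

We now prove Theorem \ref{T2}. The variety $X_m(\Gamma)$ is defined over $\Q$, its coordinate ring is generated by traces, and each of its points comes from a representation (\cite{LM}, Chapter 1). We may therefore work over $\C$. Taking a point generic over $\overline\Q$ in a component of largest dimension, we see that it suffices to prove the following.

\begin{prop}\label{P:tr}
For any $\rho\colon\Gamma\to GL_m(\C)$, the eigenvalues of the elements of $\rho(\Gamma)$ are algebraic over a field generated by the images of at most $m$ ring homomorphisms $R\to\C$.
\end{prop}

Indeed, each such image generates a field of transcendence degree at most $\delta$. We will split $\rho$ into a finite part and a part coming from a Lie algebra. For earlier decompositions of this kind, see \cite{Stb2}, \cite{Sh} and \cite{R1}.

The generators $x_\alpha(r)$ of $\Gamma$ are additive in $r$ and satisfy
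\begin{equation}\label{E:Ch}
[x_\beta(r),x_\gamma(t)]=\prod_{i,j>0}x_{i\beta+j\gamma}(N^{ij}_{\beta\gamma}r^it^j)\qquad(\beta+\gamma\neq0).
\end{equation}
Here the $N^{ij}_{\beta\gamma}$ are integers, and the $N_{\beta\gamma}=N^{11}_{\beta\gamma}$ are the structure constants for the root vectors $v_\alpha$ in a Chevalley basis of the complex simple Lie algebra $\g$ of type $\Phi$ (see \cite{Stb1}). These relations define the Steinberg group $\mathrm{St}(\Phi,R)$. We will use the following property:
\begin{itemize}
\item[($*$)] every root $\alpha$ is a sum of roots $\beta+\gamma$ such that $N_{\beta\gamma}\in R^\times$ and all other roots $i\beta+j\gamma$ with $i,j>0$ are longer than $\alpha$.
\end{itemize}
It suffices to check this in an irreducible subsystem of rank $2$, up to its Weyl group. Type $A_2$ is clear. Otherwise, let $a$ and $b$ be the long and short simple roots. In $B_2$, use the pairs $(a,b)$ and $(a+b,b)$. In $G_2$, use $(a,a+3b)$ and $(a+b,b)$. In both cases the constants are $\pm1$ and $\pm2$, respectively.

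We also need Schur's theorem that a group whose center has finite index has finite commutator subgroup, and the following standard fact.

\begin{lemma}\label{L:nil}
Let $N\subset GL_m(\C)$ be a closed nilpotent subgroup. Its semisimple elements centralize $N^\circ$, and the Jordan components $g\mapsto g_s$, $g\mapsto g_u$ are homomorphisms with commuting images.
\end{lemma}

\begin{proof}
For $g\in N$, an iterate of $x\mapsto[g,x]$ is constant, so $\mathrm{Ad}\,g$ is unipotent on $\mathrm{Lie}\,N$. If $g$ is semisimple, it therefore lies in the centralizer $Z$ of $N^\circ$ in $N$. The unipotent elements lie in $N^\circ$ and form a subgroup (\cite{Bo}, 10.6). By Schur's theorem, $[Z,Z]$ is finite. The unipotent part of a product of two semisimple elements lies in $[Z,Z]$, and so is trivial. Thus the semisimple elements also form a subgroup, and the lemma follows.
\end{proof}

Write $\rho(x_\alpha(r))=s_\alpha(r)u_\alpha(r)$ for the Jordan decomposition. For each system $\Psi$ of positive roots, the closure $N_\Psi$ of the group generated by the $\rho(x_\alpha(R))$, $\alpha\in\Psi$, is nilpotent. Any two roots with $\beta+\gamma\neq0$ lie in a common $\Psi$. By Lemma \ref{L:nil}, both families $s_\alpha$ and $u_\alpha$ are additive and satisfy (\ref{E:Ch}), and $s_\beta(r)$ commutes with $u_\gamma(t)$ when $\beta+\gamma\neq0$.

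\begin{lemma}\label{L:fin}
The group $\Sigma$ generated by all $s_\alpha(r)$ is finite.
\end{lemma}

\begin{proof}
Let $J$ be the set of $r\in R$ such that $\rho(x_\beta(r))\in N_\Psi^\circ$ for all $\Psi$ and all $\beta\in\Psi$. It is an additive subgroup of finite index, so it generates an ideal $I$ of finite index. Write $\alpha=\beta+\gamma$ as in ($*$). For $r\in J$ and $t\in R$, Lemma \ref{L:nil} gives $[s_\beta(r),s_\gamma(t)]=1$. By (\ref{E:Ch}), we obtain $s_\alpha(I)=1$, first for long $\alpha$ and then for short $\alpha$. Hence $\Sigma$ is a quotient of $\mathrm{St}(\Phi,R/I)$.

This group is perfect, again by (\ref{E:Ch}) and ($*$). For a finite commutative ring $S$, the kernel of $\mathrm{St}(\Phi,S)\to E(\Phi,S)$ is central (\cite{St}, Lemma 2.12 and Theorem 2.13; cf.~\cite{R1}, Proposition 4.5). So $\mathrm{St}(\Phi,R/I)$ is finite by Schur's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:tr}]
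Extend $r\mapsto\log u_\alpha(r)$ to a $\C$-linear map $Y_\alpha$ on $A=R\otimes_\Z\C$. In the relation (\ref{E:Ch}) for the $u_\alpha$, replace $r,t$ by $\lambda r,\mu t$ with $\lambda,\mu\in\Z$. Both sides are polynomials in $\lambda,\mu$. Comparing the coefficients of $\lambda\mu$ gives
\begin{equation}\label{E:Lie}
[Y_\beta(a),Y_\gamma(b)]=N_{\beta\gamma}Y_{\beta+\gamma}(ab)\qquad(a,b\in A,\ \beta+\gamma\neq0),
\end{equation}
where the right side is zero if $\beta+\gamma\notin\Phi$. In particular, $Y_{-\alpha}(a)$ is a bracket of elements attached to roots other than $-\alpha$, so it commutes with $s_\alpha(r)$. Thus $\Sigma$ commutes with all $u_\beta(t)$. Every element of $\rho(\Gamma)$ is therefore the product of an element of finite order and a commuting element $u$ of the group generated by the $u_\beta(t)$. It remains to consider the eigenvalues of such $u$.

Let $W$ be a composition factor of $\C^m$ under the Lie algebra generated by the $Y_\alpha(A)$, and let $\h$ be the image of this algebra in $\mathrm{End}(W)$. We keep the notation $Y_\alpha$ for the induced maps. The algebra $\h$ is perfect by (\ref{E:Lie}) and acts irreducibly, so it is semisimple or zero (\cite{Hu}, 19.1).

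We claim that $v_\alpha\otimes a\mapsto Y_\alpha(a)$ extends to a homomorphism $\g\otimes A\to\h$. The argument is the usual one for central extensions (cf.~\cite{Ka}). In $(\g\otimes A)\oplus\h$, put
$$
\fL_\alpha=\{(v_\alpha\otimes a,Y_\alpha(a))\mid a\in A\},\qquad \fL_0=\sum_\alpha[\fL_\alpha,\fL_{-\alpha}].
$$
By (\ref{E:Lie}) and the Jacobi identity, $[\fL_\alpha,\fL_{-\alpha}]$ normalizes $\fL_\beta$ for $\beta\neq\pm\alpha$. It also normalizes $\fL_{\pm\alpha}$, each of which is the bracket of two such spaces $\fL_\beta$. So $\fL=\fL_0+\sum\fL_\alpha$ is a subalgebra, and it projects onto $\g\otimes A$. Suppose $z=(0,y)\in\fL$. Comparing root components in $\g\otimes A$ shows that $z\in\fL_0$. Then $[z,\fL_\beta]$ lies in $\fL_\beta$ and has zero first projection, so it vanishes. Thus $y$ is central in $\h$, and $y=0$. Hence $\fL$ is the graph of the required homomorphism.

By Schur's lemma, its kernel is $\g\otimes\mathfrak a$ for a subspace $\mathfrak a\subset A$, and $\mathfrak a$ is an ideal because $[\g,\g]=\g$. Since $\h\simeq\g\otimes(A/\mathfrak a)$ has no nonzero nilpotent ideals, the finite-dimensional algebra $A/\mathfrak a$ is reduced. So $A/\mathfrak a\simeq\C^d$, and we obtain ring homomorphisms $f_1,\dots,f_d\colon R\to\C$ with $d\leq\mathrm{rk}\,\h\leq\dim W$. The $\g^d$-module $W$ has a basis in which the Chevalley basis acts by rational matrices. In this basis, $Y_\alpha(r)=\sum_if_i(r)M_{\alpha,i}$ with $M_{\alpha,i}$ rational. Hence every $u$ acts on $W$ by a matrix over the field generated by $f_1(R),\dots,f_d(R)$.

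Letting $W$ run through the factors of a composition series, we obtain at most $m$ homomorphisms in all. This proves the proposition, and with it Theorem \ref{T2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} A.~Borel, \emph{Linear Algebraic Groups}, 2nd ed., GTM 126, Springer, 1991.

\bibitem{BT} A.~Borel, J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. {\bf 97} (1973), 499--571.

\bibitem{Dr} P.K.~Draxl, \emph{Skew Fields}, LMS Lecture Note Series 81, Cambridge University Press, 1983.

\bibitem{EJK} M.~Ershov, A.~Jaikin-Zapirain, M.~Kassabov, \emph{Property (T) for groups graded by root systems}, Mem. Amer. Math. Soc. {\bf 249} (2017), no.~1186.

\bibitem{Gi} P.~Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Exp.~983, Ast\'erisque {\bf 326} (2009), 39--81.

\bibitem{Hu} J.E.~Humphreys, \emph{Introduction to Lie Algebras and Representation Theory}, GTM 9, Springer, 1972.

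\bibitem{KS} M.~Kassabov, M.~Sapir, \emph{Nonlinearity of matrix groups}, J. Topol. Anal. {\bf 1} (2009), 251--260.

\bibitem{Ka} C.~Kassel, \emph{K\"ahler differentials and coverings of complex simple Lie algebras extended over a commutative algebra}, J. Pure Appl. Algebra {\bf 34} (1984), 265--275.

\bibitem{LR} L.~Lifschitz, A.S.~Rapinchuk, \emph{On abstract homomorphisms of Chevalley groups with nonreductive image, I}, J. Algebra {\bf 242} (2001), 374--399.

\bibitem{LM} A.~Lubotzky, A.~Magid, \emph{Varieties of representations of finitely generated groups}, Mem. Amer. Math. Soc. {\bf 58} (1985), no.~336.

\bibitem{Pl} V.P.~Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Math. USSR-Izv. {\bf 10} (1976), 211--243.

\bibitem{R1} I.A.~Rapinchuk, \emph{On linear representations of Chevalley groups over commutative rings}, Proc. Lond. Math. Soc. {\bf 102} (2011), 951--983; arXiv:1005.0422.

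\bibitem{R2} I.A.~Rapinchuk, \emph{On abstract representations of the groups of rational points of algebraic groups and their deformations}, Algebra Number Theory {\bf 7} (2013), 1685--1723; arXiv:1111.6292.

\bibitem{R3} I.A.~Rapinchuk, \emph{Abstract homomorphisms of algebraic groups and applications}, arXiv:1306.5495.

\bibitem{RR} I.A.~Rapinchuk, J.~Ruiter, \emph{On abstract homomorphisms of some special unitary groups}, arXiv:2107.07351.

\bibitem{Sh} D.K.~Shenfeld, \emph{On semisimple representations of universal lattices}, Groups Geom. Dyn. {\bf 4} (2010), 179--193.

\bibitem{St} M.R.~Stein, \emph{Surjective stability in dimension $0$ for $K_2$ and related functors}, Trans. Amer. Math. Soc. {\bf 178} (1973), 165--191.

\bibitem{Stb1} R.~Steinberg, \emph{Lectures on Chevalley Groups}, Yale University, 1968.

\bibitem{Stb2} R.~Steinberg, \emph{Some consequences of the elementary relations in $SL_n$}, Contemp. Math. {\bf 45} (1985), 335--350.

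\end{thebibliography}

\end{document}
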